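\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}

\begin{document}

\title[Smooth rational curves of bounded degree]{The maximal number of smooth rational curves of bounded degree on a K3 surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an asymptotic formula for the largest number of smooth rational curves of degree at most $d$ on a K3 surface of fixed degree, both over the complex numbers and over arbitrary fields.
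For smooth complex quartics this number is asymptotic to $d^{18}/(224040960\,e\log d)$.
The proof combines a uniform spectral gap for the symmetry group of the nef cone with Siegel's mass formula.
\end{abstract}

\maketitle

\section{Introduction}
A polarized K3 surface of degree $h$ is a K3 surface $X$ over an algebraically closed field together with an ample class $H$ such that $H^2=h$. Smooth quartics in $\mathbb{P}^3$ are the basic example. We write $N(X,d)$ for the number of smooth rational curves $C\subset X$ with $H.C\leq d$. It is a classical problem to find out how many such curves there can be. Set
\[M_h(d)=\max\{N(X,d)\mid X \text{ is complex and of degree } h\},\]
and let $M_h^*(d)$ be the same maximum taken over all algebraically closed fields. Sharp results are available when $d$ is very small, or small compared to $h$.

\begin{theorem}\cite{segre,rs:64,degtyarev,rs:24}
A smooth complex quartic contains at most $64$ lines and at most $800$ conics, and both bounds are attained. If $H$ is very ample, $h>84d^2$ and the characteristic is not $2$ or $3$, then $N(X,d)\leq 24$.
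\end{theorem}

The range $h\gg d$ was first studied by Miyaoka \cite{miyaoka}. For curves of a single degree $d$ it was recently completed by Degtyarev and Rams \cite{dr}.

We consider the opposite range, where $h$ is fixed and $d$ grows. On a \emph{fixed} surface of Picard number $\rho$, the growth of $N(X,d)$ was studied by Baragar \cite{baragar} and Dolgachev \cite{dolgachev}. The relevant exponent is the Hausdorff dimension of the limit set of $\Aut(X)$. It is smaller than $\rho-2$ as soon as $X$ contains a smooth rational curve, and it is known only in a few cases. This does not determine $M_h(d)$, because the best surface changes with $d$. It turns out that the maximum obeys a simple law.

\begin{theorem}[Main Theorem]\label{thm:main}
Let $h\geq 2$ be even. As $d\to\infty$,
\[
M_h(d)\sim \frac{2^{16}}{109395\,e}\cdot\frac{d^{18}}{(2h)^{9}\log d},
\qquad
M^*_h(d)\sim \frac{2^{17}}{230945\,e}\cdot\frac{d^{20}}{(2h)^{10}\log d}.
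\]
For $h\geq 4$ the same formulas hold if $H$ is required to be very ample. For large $d$, every surface attaining the maximum has Picard number $20$, respectively $22$, and $|\det \NS(X)|\asymp(\log d)^2$.
\end{theorem}

\begin{remark}
Euler's number $e$ appears for the following reason. Let $\kappa$ be the density of the $(-2)$-classes in $\NS(X)$, normalized as in Section \ref{sec:prelim}. The number of such classes of degree at most $d$ is proportional to $\kappa\, d^{\rho-2}$. If $\kappa$ is small, a proportion of about $d^{-\kappa}$ of them is irreducible. The maximum of $\kappa\, d^{-\kappa}$ is $1/(e\log d)$. The main step is to make this uniform in $X$ (Theorem \ref{thm:count}). The method needs the sum over all degrees up to $d$. It does not give an asymptotic formula for curves of degree exactly $d$.
\end{remark}

\noindent
Counting with the lowest eigenfunction of a quotient of infinite volume goes back to Lax and Phillips \cite{lp}. That the rate of escape through a small hole is asymptotic to its size is a familiar principle in dynamics, see for instance \cite{kl}. Yu \cite{yu} and Brandhorst \cite{brandhorst} compared K3 surfaces by passing to a sublattice of finite index, which removes walls and enlarges the nef cone. We use this device to adjust $\kappa$ in the complex examples.

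\section{Preliminaries}\label{sec:prelim}
Let $L$ be an even lattice of signature $(1,n)$ with $n\geq 2$. Set $m=n-1$ and $D=|\det L|$. One sheet $\HH$ of $\{y\in L\otimes\RR\mid y^2=1\}$ is a hyperbolic $n$-space. We denote its closed balls by $B(y,R)$ and its stabilizer by $O^+(L)$. For $y\in \HH$ the form
\[|v|_y^2=2(v.y)^2-v^2\]
is positive definite of determinant $D$ on $L$, and $|v.v'|\leq |v|_y|v'|_y$. A \emph{root} is a vector $r\in L$ with $r^2=-2$, and $r^\perp\subset \HH$ is its \emph{wall}. We always assume that $L$ has a root. Since $|r.y|=\sqrt2\sinh \dist(y,r^\perp)$, the roots whose walls meet $B(y,R)$ have $|r|_y$ bounded in terms of $R$.

The walls cut $\HH$ into chambers. Fix a closed chamber $P$ and let $\Gamma\subseteq O^+(L)$ be its stabilizer. Then $O^+(L)=W\rtimes\Gamma$, where $W$ is the Weyl group, and the folding map $\HH\to \HH/W=P$ does not increase distances. A root $r$ is \emph{simple} if $r.P\geq 0$ and $r^\perp$ contains a facet of $P$. Distinct simple roots have nonnegative product.

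Let $H\in L$ have square $h$, and suppose that $x=H/\sqrt h$ is an interior point of $P$. For a simple root $r$ set $s_r=\dist(x,r^\perp)$, and let $y_r$ be the point of $r^\perp$ closest to $x$. It is proportional to $H+\frac12(H.r)r$ and therefore lies in $P$. Set
\[N(T)=\#\{r \text{ simple}\mid s_r\leq T\}.\]
If $L=\NS(X)$ and $P$ is given by the nef cone, then the simple roots correspond to the smooth rational curves. Hence
\begin{equation}\label{eq:dictionary}
N(X,d)=N(T),\qquad\text{where } \sinh T=d/\sqrt{2h}.
\end{equation}

Implied constants may depend on $n$, $h$ and fixed auxiliary data such as $R$ and $\psi$ below, but never on $L$ or $H$. For instance $h|v|_x^2\in\ZZ$ for $v\in L$. So only $O(1)$ vectors of $L$ have bounded length at $x$, and $N(1)\ll 1$. We write $S_tF(y)$ for the mean of a function $F$ over the sphere of radius $t$ around $y$.

\begin{lemma}\label{lem:packing}
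Let $t\geq 1$ and let $Z\subseteq P$ be measurable. The number of simple roots $r$ with $t\leq s_r\leq t+1$ and $P\cap B(y_r,1)\subseteq Z$ is
\[\ll e^{mt}\int_{t-1}^{t+2}S_u1_Z(x)\,du.\]
In particular $N(T)\ll e^{mT}$.
\end{lemma}
\begin{proof}
Let $r$ be such a root and $y=y_r$. We claim that $|v|_y\geq 1/2$ for $0\neq v\in L$. Otherwise $v^2=v.r=0$ by integrality, and we may assume that $0<v.y<1/2$. The point $y'=\cosh(1)\,y-\sinh(1)\,r/\sqrt2$ lies between $y$ and $x$, hence in $P$. But the root $r-v$ is negative on $y$ and positive on $y'$. This is impossible for two points of one chamber.

By the claim, only $O(1)$ walls meet $B(y,2)$. So the balls $B(y_r,1)$ overlap with bounded multiplicity, and each of them meets $O(1)$ chambers. The folding map sends $B(y,1)$ into $P\cap B(y,1)$, so $\vol(P\cap B(y,1))\gg1$. Thus the number of roots is at most a constant times the volume of $\{z\in Z\mid t-1\leq \dist(x,z)\leq t+2\}$.
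\end{proof}

From now on let $n\geq 4$. Let $V$ be the volume of $O^+(L)\backslash\HH=\Gamma\backslash P$, and put $\mu=\vol/V$ on $\Gamma\backslash \HH$. Thus $\mu(P)=1$, where $\Gamma$-invariant sets are measured modulo $\Gamma$. Likewise, $\area$ denotes the $m$-dimensional volume modulo $\Gamma$, divided by $V$. A root $r$ and a general point of $r^\perp$ determine an adjacent chamber on which $r\geq0$. So, up to null sets,
\begin{equation}\label{eq:boundary}
\Gamma\backslash\partial P=\bigsqcup_r\, O^+(L)_r\backslash r^\perp ,
\end{equation}
where $r$ runs through the finitely many $O^+(L)$-orbits of roots. Set
\[\omega=\int_0^\pi\sin^{m-1}\theta\,d\theta,\qquad b=\frac1{m\omega},\qquad \kappa=b\cdot\area(\partial P).\]
We give the sphere of directions at a point total mass one. The cosine $c$ of the angle with a fixed direction then has density $\omega^{-1}(1-c^2)^{m/2-1}$, and $b$ is the mean of $\max(c,0)$.

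\begin{theorem}\cite{bs}\label{thm:gap}
On the orthogonal complement of the constants in $L^2(O^+(L)\backslash\HH)$ the nonnegative Laplacian is at least $(2n-3)/4$. In particular it is at least $1$.
\end{theorem}

\begin{theorem}\cite{dm}, \cite[\S3]{emv}\label{thm:tight}
For $k\geq2$ and $\epsilon>0$ there is a $\delta>0$ with the following property. Let $K$ be a lattice of signature $(1,k)$ with hyperbolic space $\HH_K$. Outside a proportion $\epsilon$ of the points $y\in O^+(K)\backslash \HH_K$, we have $|v|_y^2\geq \delta\,|\det K|^{1/(k+1)}$ for all $0\neq v\in K$.
\end{theorem}

This is the non-divergence theorem for unipotent flows, applied to the orbit of $SO^+(1,k)$ through the rescaled lattice $K$. It is uniform in $K$ because this group is generated by unipotents and acts irreducibly. For $R>0$ let $Y_R$, respectively $Z_R$, be the set of $y\in P$ such that $B(y,R)$ meets at least one wall, respectively at least two walls.

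\begin{corollary}\label{cor:sparse}
We have $V\ll D^{(n+2)/2}$ and $\mu(Y_R)\ll\kappa$. If $R$ is fixed and $D\to\infty$, then
\[\mu(Y_R)=o(1),\qquad \area(\partial P\cap Z_R)=o(\kappa),\qquad \mu(Z_R)=o(\kappa).\]
\end{corollary}
\begin{proof}
The volume bound is standard (cf.\ \cite{emv}). By Theorem \ref{thm:tight} and Minkowski reduction, for half of all points $y$ there is a basis $(v_i)$ of $L$ with $|v_i|_y^2\ll D^{1/(n+1)}$. These bases have $O(D^{(n+2)/2})$ Gram matrices, and the Gram matrix determines the basis up to $O(L)$. For a fixed basis the forms $|\cdot|_y$ in question are comparable to each other, since they have determinant $D$. As $|y'|_y^2=\cosh (2\dist(y,y'))$, the corresponding points $y$ form a set of bounded diameter. This bounds $V$.

Theorem \ref{thm:tight} also gives $\mu(Y_R)=o(1)$. Next let $y\in r^\perp$, and suppose that a second wall $r'^\perp$ meets $B(y,R)$. Then $2r'+(r.r')r$ is a nonzero vector of bounded length at $y$ in the orthogonal complement of $r$ in $L$. The determinant of this complement is at least $D/2$ in absolute value. Applying Theorem \ref{thm:tight} to each term of \eqref{eq:boundary}, we get $\area(\partial P\cap Z_R)=o(\kappa)$.

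Finally, every point of $Y_R$ lies on a normal segment of length $R$ starting on $\partial P$. For a point of $Z_R$ the segment starts on $\partial P\cap Z_{2R}$. This gives the two remaining bounds.
\end{proof}

For an even lattice $K$, an even integer $k\neq0$ and a prime $q$, the local density is
\[\alpha_q(K,k)=\lim_{i\to\infty}q^{-i(\rk K-1)}\,\#\{v\in K/q^iK\mid v^2/2\equiv k/2 \bmod q^i\}.\]
The usual formulas for unimodular lattices show that, uniformly in $k$,
\begin{equation}\label{eq:local}
\alpha_q(K,k)\asymp1\quad\text{and}\quad\alpha_q(K,k)=1+O(q^{-2})
\end{equation}
whenever $K\otimes\ZZ_q$ has an even unimodular summand of rank at least $6$.

\begin{theorem}[Siegel]\cite{siegel35,siegel51}\label{thm:siegel}
There are constants $c_n,c_n'>0$ such that the following holds.
\begin{enumerate}
\item $\kappa=c_nD^{-1/2}\prod_q\alpha_q(L,-2)$.
\item Let $K$ be even and negative definite of rank $n$, and let $k>0$ be even. Set $A(K,k)=\#\{v\in K\mid v^2=-k\}$. The mean of $A(K',k)$ over the classes $K'$ in the genus of $K$, with weights $|O(K')|^{-1}$, is
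\[c_n'\,k^{n/2-1}|\det K|^{-1/2}\prod_q\alpha_q(K,-k).\]
\end{enumerate}
\end{theorem}
By \eqref{eq:boundary}, part (1) is the mass formula for the representations of $-2$ by the indefinite lattice $L$.

\section{Proof of the main theorem}
In this section $n\in\{19,21\}$, so $m$ is even. Norms and scalar products refer to $L^2(\Gamma\backslash\HH,\mu)$, and $\Delta$ is the nonnegative Laplacian on this space. Note that $\Gamma\backslash\HH$ has infinite volume.

\begin{lemma}\label{lem:poincare}
For $f\in C_c^\infty(\Gamma\backslash\HH)$ we have
\[\|f-\langle f,1_P\rangle 1_P\|^2\leq 2\|\nabla f\|^2.\]
\end{lemma}
\begin{proof}
Composing $f|_P$ with the folding map gives an $O^+(L)$-invariant Lipschitz function. So $\int_P(f-\langle f,1_P\rangle)^2d\mu\leq\|\nabla f\|^2$ by Theorem \ref{thm:gap}.

Let $\tau$ be the distance to $P$. The vector field $\xi=\tanh(\tau)\nabla\tau$, extended by zero to $P$, is $\Gamma$-invariant and locally Lipschitz. Where the nearest point of $P$ lies on a face of dimension $k\leq m$, we have
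\[\dv\nabla\tau=k\tanh\tau+(m-k)\coth\tau\geq m\tanh\tau.\]
Hence $\dv\xi-|\xi|^2\geq 1+(m-2)\tanh^2\tau\geq1$ almost everywhere outside $P$. Integration by parts yields
\[0\leq\|\nabla f+f\xi\|^2\leq\|\nabla f\|^2-\int_{\HH\setminus P}f^2\,d\mu.\qedhere\]
\end{proof}

Let $\lambda$ be the bottom of the spectrum of $\Delta$. By the lemma, the spectrum in $[0,1/2)$ has total multiplicity at most one. Suppose that $\lambda<1/4$. Then $\lambda$ is a simple eigenvalue with a positive eigenfunction $f_0$ of norm one. Since the volume is infinite, $\lambda>0$. Write
\[\lambda=\eta(m-\eta)\ \text{ with }\ 0<\eta<1,\qquad \beta=\langle f_0,1_P\rangle,\qquad a=\beta f_0(x).\]
The lemma gives $\|f_0-\beta1_P\|^2=\|1_P-\beta f_0\|^2=1-\beta^2\leq2\lambda$. In particular $f_0(x)\leq 2a$, and for $\Gamma$-invariant $Z\subseteq P$
\begin{equation}\label{eq:pairing}
\langle 1_Z,f_0\rangle\leq\mu(Z)+\sqrt{2\lambda\mu(Z)}.
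\end{equation}
If $\lambda\geq1/4$, we set $f_0=0$ and $a=\eta=0$.

The operator $S_t$ is a function of $\Delta$. At a spectral value $\lambda'$ it acts by the spherical function $\varphi_{\lambda'}(t)$, and $|\varphi_{\lambda'}|\leq\varphi_{\lambda''}$ if $0\leq\lambda''\leq\min(\lambda',m^2/4)$. For $0\leq\eta\leq1$ one has
\[\varphi_{\eta(m-\eta)}(t)=\frac{e^{-\eta t}}{\omega}\int_0^\pi\left(\cos^2\tfrac\theta2+e^{-2t}\sin^2\tfrac\theta2\right)^{-\eta}\sin^{m-1}\theta\,d\theta.\]
Thus $|\varphi_{\lambda'}(t)|\ll e^{-t/4m}$ for $\lambda'\geq1/4$. For $\lambda<1/4$ we get, uniformly in $t\geq0$,
\begin{equation}\label{eq:spherical}
1\leq e^{\eta t}\varphi_\lambda(t)\leq 1+O(\eta),\qquad
\varphi_\lambda'(t)=-\eta e^{-\eta t}\bigl(1+O(\eta+e^{-2t})\bigr).
\end{equation}

\begin{lemma}\label{lem:rate}
If $D\to\infty$, then $\lambda\to0$ and $\eta\sim\kappa$.
\end{lemma}
\begin{proof}
Set $G(t)=\langle S_t1_P,1_P\rangle$. Since $P$ is convex, $1-G(t)$ is the measure of the unit tangent vectors on $P$ whose geodesic leaves $P$ before time $t$. In particular $G(1)\geq1-\mu(Y_1)\to1$, which forces $\lambda\to0$.

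Parametrize these vectors by the exit point $z$, the exit direction and the exit time. The density in these coordinates is the cosine of the angle with the normal. If $z\notin Z_t$, then all exit times in $[0,t]$ occur. Therefore
\[bt\area(\partial P\setminus Z_t)\leq 1-G(t)\leq bt\area(\partial P).\]
By Corollary \ref{cor:sparse}, $1-G(t)\sim\kappa t$ for fixed $t$. On the other hand
\[G(t)=\beta^2\varphi_\lambda(t)+O(\lambda)=e^{-\eta t}+O(\eta),\]
with a constant independent of $t$. So $\kappa/\eta=1+O(1/t)+o(1)$ for every fixed $t$.
\end{proof}

\begin{lemma}\label{lem:pointwise}
Let $\psi\in C_c^\infty(\RR)$ and $F\in L^2(\Gamma\backslash\HH)$. For $t$ large in terms of $\psi$,
\[\int\psi(u-t)S_uF(x)\,du=\langle F,f_0\rangle f_0(x)\int\psi(u-t)\varphi_\lambda(u)\,du+O\bigl(D^ne^{-t/4m}\|F\|\bigr).\]
\end{lemma}
\begin{proof}
We may assume that $F\perp f_0$, so that $F$ has spectral support in $[1/4,\infty)$. The function $E=\int\psi(u-t)S_uF\,du$ is the convolution of $F$ with a constant multiple of the radial kernel $\psi(u-t)\sinh^{-m}u$. Applying $\Delta^j$ gives a radial kernel with bounded $L^1$-norm, supported in the same shell. Hence $\|\Delta^jE\|\ll e^{-t/4m}\|F\|$ for $j\leq n$.

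Only $O(1)$ elements $\gamma\in\Gamma$ satisfy $\dist(x,\gamma x)\leq2$. Indeed, $\gamma H$ has bounded length at $x$, and the stabilizer of $H$ is a finite subgroup of $GL_{n+1}(\ZZ)$. Now local elliptic estimates give
\[|E(x)|^2\ll\sum_{j\leq n}\int_{B(x,1)}|\Delta^jE|^2\,d\!\vol\ll V\sum_{j\leq n}\|\Delta^jE\|^2,\]
and we conclude by Corollary \ref{cor:sparse}.
\end{proof}

If $D$ is very large, Lemma \ref{lem:pointwise} gives no information. In that case there are few roots anyway.

\begin{lemma}\label{lem:large}
For $\epsilon>0$ we have $N(T)\ll_\epsilon e^{(m+\epsilon)T}\bigl(e^{-T}+D^{-1/2n}\bigr)$.
\end{lemma}
\begin{proof}
The orthogonal complement $K$ of $H$ in $L$ is negative definite with $|\det K|\geq D/h$. The map $r\mapsto hr-jH$ shows that
\begin{equation}\label{eq:degree}
\#\{r \text{ root}\mid H.r=j\}\leq A\bigl(K,h(j^2+2h)\bigr).
\end{equation}
Here $j\ll e^T$. Let $v_1,\dots,v_n$ be a Minkowski reduced basis of $K$, so $|v_n|\gg D^{1/2n}$. A vector $\sum k_iv_i$ counted on the right has $|k_i|\ll e^T/|v_i|$. Thus there are $O\bigl(e^{(n-3)T}(1+e^TD^{-1/2n})\bigr)$ choices for $(k_3,\dots,k_n)$. Fix one. If $|v_2|\ll e^T$, then $(k_1,k_2)$ lies on an ellipse with integer coefficients of size $O(e^{2T})$. This leaves $O(e^{\epsilon T})$ solutions by the divisor bound. Otherwise $k_2=0$ and there are at most two. Now sum over $j$.
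\end{proof}

The following is the uniform count announced in the introduction. Let $g(t)=S_t1_P(x)$. This is the measure of the directions at $x$ whose ray is still in $P$ at time $t$.

\begin{theorem}\label{thm:count}
Consider a sequence of data $(L,P,H)$ and of numbers $T_0,T\to\infty$ with $\log D=o(T_0)$ and $T_0=o(T)$. Then
\[N(T)=\omega\cosh^m(T)\,\bigl(a\eta e^{-\eta T}+o(1/T)\bigr)\qquad\text{and}\qquad a\leq(1+o(1))\,e^{\eta(T_0+1)}.\]
If moreover $D\to\infty$ and $g(T_0+1)\to1$, then $a\geq1-o(1)$.
\end{theorem}
\begin{proof}
Apply Lemma \ref{lem:pointwise} with $F=1_P$, $t=T_0$ and a function $\psi\geq0$ of integral one supported in $[0,1]$. The left side lies between $g(T_0+1)$ and $1$. By \eqref{eq:spherical} and Lemma \ref{lem:rate} this gives both statements about $a$. It follows that
\begin{equation}\label{eq:size}
a\eta e^{-\eta t}\ll1/T\qquad\text{for }t\geq T/2.
\end{equation}
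Set $w=a\eta e^{-\eta T}$ and define a measure on $\RR$ by
\[\nu=b\sum_{r\text{ simple}}\cosh^{-m}(s_r)\,\delta_{s_r},\qquad\text{so that}\qquad N(T)=m\omega\int_{[0,T]}\cosh^m(s)\,d\nu(s).\]
By Lemma \ref{lem:packing}, $\nu([t,t+1])\ll1$ for all $t$. So the roots with $s_r\leq T/2$ contribute only $O(e^{mT/2})$ to $N(T)$.

Passing to a subsequence, we may assume that $\lambda$ is bounded away from zero or tends to zero. In the first case we apply Lemmas \ref{lem:packing} and \ref{lem:pointwise} with $Z=P$. They show that $\nu([T/2,T])$ is exponentially small in $T$. So is $w$, and the formula holds.

Now let $\lambda\to0$. There are only finitely many lattices of given rank and determinant, and each has $\lambda>0$. Hence $D\to\infty$ and $\kappa\sim\eta$. Fix $R>0$. Call a simple root \emph{bad} if $y_r\in Z_R$, and let $\nu'$ be the part of $\nu$ coming from bad roots. By Corollary \ref{cor:sparse} and \eqref{eq:pairing},
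\[\langle1_{Y_1},f_0\rangle\ll\eta,\qquad\langle1_{Z_{R+1}},f_0\rangle=o(\eta).\]
Apply Lemmas \ref{lem:packing} and \ref{lem:pointwise} to these two sets. With \eqref{eq:size} we get, uniformly for $t\geq T/2$,
\begin{equation}\label{eq:mass}
\nu([t,t+1])\ll1/T,\qquad\nu'([t,t+1])=o(1/T).
\end{equation}
We claim that for every $\psi\in C_c^\infty(\RR)$
\begin{equation}\label{eq:claim}
\int\psi(s-T)\,d\nu(s)=w\int\psi(u)\,du+o(1/T).
\end{equation}
Given this, we approximate $e^{mu}1_{\{u\leq0\}}$ from above and below on compact intervals and control the tail by \eqref{eq:mass}. This yields the formula for $N(T)$.

To prove the claim, first consider one wall, at distance $s=s_r$ from $x$. Let $\Omega_r$ be the set of directions whose ray meets it, and let $t_r$ be the time at which this happens. If $c$ is the cosine of the angle with the direction of $y_r$, then $\tanh t_r=\tanh(s)/c$. Hence, for $t\geq1$, the set $\{t_r\geq t\}\subseteq\Omega_r$ has measure
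\begin{equation}\label{eq:tail}
\ll e^{-ms}e^{-2(t-s)}.
\end{equation}
For large $s$ substitute $1-c^2=(1-e^{-2u})\cosh^{-2}s$ with $u\geq0$. Then we have $t_r=s+u+O(e^{-2s})$, and the measure on $\Omega_r$ becomes
\[\bigl(1+O(e^{-2s})\bigr)\,b\cosh^{-m}(s)\;d\bigl((1-e^{-2u})^{m/2}\bigr).\]
The last factor is the convolution of the measures $2je^{-2ju}du$ on $[0,\infty)$ for $1\leq j\leq m/2$, as one sees from its Laplace transform. Convolution with it is therefore inverted by a differential operator. Namely, set
\[\chi=\prod_{j=1}^{m/2}\Bigl(1-\frac1{2j}\frac{d}{du}\Bigr)\psi\ \in C_c^\infty(\RR).\]
Then $\int\chi=\int\psi$, and
\begin{equation}\label{eq:cap}
\int_{\Omega_r}\chi(t_r-T)=b\cosh^{-m}(s)\bigl(\psi(s-T)+O(e^{-2s})\bigr).
\end{equation}
We sum over the simple roots, using \eqref{eq:cap} for $s_r\geq T/2$ and \eqref{eq:tail} for $s_r<T/2$. This gives
\begin{equation}\label{eq:full}
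\sum_r\int_{\Omega_r}\chi(t_r-T)=\int\psi(s-T)\,d\nu(s)+O(e^{-T}).
\end{equation}

Next let $\Omega_r'\subseteq\Omega_r$ consist of the rays which leave $P$ through the facet of $r$. Up to a null set, the $\Omega_r'$ partition the set of rays leaving $P$. By Lemma \ref{lem:pointwise}, \eqref{eq:spherical} and \eqref{eq:size},
\begin{equation}\label{eq:exit}
\begin{split}
\sum_r\int_{\Omega_r'}\chi(t_r-T)&=\int\chi'(t-T)g(t)\,dt\\
&=-a\int\chi(t-T)\varphi_\lambda'(t)\,dt+o(1/T)=w\int\psi+o(1/T).
\end{split}
\end{equation}

It remains to compare the left sides of \eqref{eq:full} and \eqref{eq:exit}. Only roots with $s_r\leq T+O(1)$ occur in them. By \eqref{eq:tail} and \eqref{eq:mass}, the bad roots and those with $s_r<T/2$ contribute $o(1/T)$ to both. If $r$ is not bad, then its facet contains $r^\perp\cap B(y_r,R)$. So $\cosh t_r\geq\cosh s_r\cosh R$ on $\Omega_r\setminus\Omega_r'$, and this set contributes only if $s_r\leq T-R+O(1)$. By \eqref{eq:tail} and \eqref{eq:mass}, the two sums thus differ by $O(e^{-2R}/T)+o(1/T)$, where the implied constant does not depend on $R$. Since $R$ is arbitrary, \eqref{eq:claim} follows.
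\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $n=19$ for $M_h$ and $n=21$ for $M_h^*$. Then $\omega=2^{16}/109395$ and $\omega=2^{17}/230945$, respectively. With $T$ as in \eqref{eq:dictionary}, we have to show that the maximum is asymptotic to $\omega\cosh^m(T)/(eT)$.

\emph{Upper bound.} Take a sequence of polarized K3 surfaces of degree $h$, with $d\to\infty$. We may pass to subsequences. The Picard number is at most $n+1$. If it is smaller, then $N(X,d)\ll e^{(m-1)T}$ by Lemma \ref{lem:packing}; for Picard number at most $2$ there are at most two smooth rational curves. So let it be $n+1$. If $(\log D)/T$ is bounded away from zero, then $N(T)=o(e^{mT}/T)$ by Lemma \ref{lem:large}. If $\log D=o(T)$, then Theorem \ref{thm:count} applies with a suitable $T_0$, and
\begin{equation}\label{eq:optimum}
\frac{T\,N(T)}{\omega\cosh^mT}\leq(1+o(1))\,\eta T\,e^{-(1-o(1))\eta T}+o(1)\leq\frac1e+o(1).
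\end{equation}

\emph{Lower bound.} Let $\ell$ be an odd prime. For $n=19$ let $X_\ell$ be the complex K3 surface with transcendental lattice $\langle2\rangle\oplus\langle2\ell^2\rangle$ \cite{si}. Its N\'eron--Severi lattice is
\[L_\ell=U\oplus E_8(-1)^{2}\oplus\langle-2\rangle\oplus\langle-2\ell^2\rangle,\]
a sublattice of index $\ell$ in a fixed lattice. For $n=21$ let $X_\ell$ be the supersingular K3 surface of Artin invariant one in characteristic $\ell$ \cite{ogus}. Then $L_\ell=\NS(X_\ell)$ has determinant $-\ell^2$. In both cases $L_\ell\otimes\ZZ_q$ does not depend on $\ell\neq q$, and the discriminant group has at most two generators. By Lemma \ref{lem:rate}, Theorem \ref{thm:siegel}(1) and \eqref{eq:local}, there is a constant $\kappa_0>0$ with $\eta\sim\kappa\sim\kappa_0/\ell$. By the prime number theorem we can choose $\ell\sim\kappa_0T$. Then $\eta T\to1$. Set $T_0=\sqrt\ell$.

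We still have to choose the polarization. By \cite[\S1.13]{nikulin}, $L_\ell$ is unique in its genus and splits off $U$. So it contains a primitive vector of square $h$. Let $K$ be the orthogonal complement. Any $K'$ in the genus of $K$ can be glued to $\langle h\rangle$ in the same way as $K$. Hence $K'$ is again the complement of a primitive vector $H\in L_\ell$ of square $h$. Consider
\[\Sigma(K')=A(K',h)+A(K',4h)+\sum_{j}\frac{A\bigl(K',h(j^2+2h)\bigr)}{(1+j)^m},\]
where $0\leq j\leq\sqrt{2h}\sinh(T_0+1)$. The discriminant group of $K$ has at most three generators, and $|\det K|\asymp\ell^2$. By Theorem \ref{thm:siegel}(2) and \eqref{eq:local}, the mean of $\Sigma$ over the genus is
\[\ll\frac1\ell\sum_j\frac1{1+j}\ll\frac{T_0}{\ell}=\ell^{-1/2}.\]
Choose $K'$ and $H$ with $\Sigma(K')\ll\ell^{-1/2}$. For large $\ell$ the integers $A(K',h)$, $A(K',4h)$ and $A(K',2h^2)$ vanish. So no root is orthogonal to $H$, and no isotropic vector $v$ has $H.v\in\{1,2\}$. After applying an element of $\pm W$, the class $H$ is ample. If $h\geq4$, it is very ample by Saint-Donat's criterion \cite{sd}.

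The rays from $x$ which meet the wall of a root $r$ with $H.r=j$ have measure $O((1+j)^{-m})$. So \eqref{eq:degree} gives $1-g(T_0+1)\ll\Sigma(K')\to0$. By Theorem \ref{thm:count} we get $a\geq1-o(1)$ and
\[N(X_\ell,d)\geq(1-o(1))\,\frac{\omega\cosh^mT}{eT}.\]

\emph{Extremal surfaces.} Take a sequence of surfaces attaining the maximum. By the proof of the upper bound they eventually have Picard number $n+1$, and \eqref{eq:optimum} forces $\eta T\to1$. Hence $D\to\infty$ and $\kappa\sim1/\log d$. By Theorem \ref{thm:siegel}(1) it remains to see that $\prod_q\alpha_q(L,-2)\asymp1$. For $n=19$ this follows from \eqref{eq:local}, since the discriminant group has at most two generators. For $n=21$ the discriminant group is $(\ZZ/p\ZZ)^{2\sigma}$, where $p$ is the characteristic and $\sigma\leq10$ \cite{artin}. Thus $p\to\infty$, and \eqref{eq:local} applies to all $q\neq p$. The form has rank at least two modulo $p$, so $\alpha_p(L,-2)=1+O(1/p)$.
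\end{proof}

In particular, no single characteristic is responsible for the second formula of Theorem \ref{thm:main}. The extremal surfaces are supersingular with $p^\sigma\asymp\log d$.

\end{document}
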